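\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\sech}{sech}
\newcommand{\R}{\mathbb R}
\newcommand{\bq}{\mathbf q}

\begin{document}

\title{Harmonic Map Heat Flow into Analytic Targets:\\
Failure of the \L ojasiewicz--Simon Inequality\\
and Nonuniqueness of Bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Simon's convergence theory for real-analytic targets does
not extend to bubble trees. There is a closed real-analytic Riemannian
manifold for which the \L ojasiewicz--Simon inequality fails, with every
exponent greater than one, near a tree made of two embedded harmonic
spheres. For each $k$ we construct a global harmonic map heat flow from
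the round sphere into a closed analytic manifold whose distance from its
limit is comparable to the reciprocal of the $k$-fold iterated logarithm
of time. We also construct a global flow into a closed analytic manifold
whose bubbles depend on the sequence of times. It produces a continuum of
pairwise nonisometric minimal spheres, and even the number of bubbles
varies. Its domain is the two-sphere with a fixed smooth metric
arbitrarily close to the round one. Both constructions follow from a
theorem which realizes constrained finite-dimensional gradient
trajectories as bubbling solutions.
\end{abstract}

\section{Introduction}

Bubbling is the only obstruction to compactness for the harmonic map heat
flow
\begin{equation}\label{eq:flow}
 \partial_tf=\tau_h(f)
\end{equation}
from a closed surface $(\Sigma,h)$ into a closed manifold $(N,g)$. Along
suitable times tending to infinity, a solution splits into a harmonic map
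and finitely many harmonic spheres \cite{Struwe,DT,Parker,QT}. This leaves
a basic question: does the flow converge to one bubble tree, and how
quickly?

For smooth targets, limits and bubbles need not be unique \cite{T97,Twind}.
For real-analytic targets, and in the absence of bubbles, Simon
\cite{Simon} answered the question by means of the inequality
\begin{equation}\label{eq:LS}
 |E(f)-E_*|\le C\|\tau_h(f)\|_{L^2}^{\gamma},\qquad\gamma>1,
\end{equation}
which holds near any harmonic map of energy $E_*$. It gives a unique limit
and a polynomial rate, for every smooth metric $h$.

Much work has gone into extending \eqref{eq:LS} to neighborhoods of bubble
trees. For maps between round two-spheres there are the inequalities of
Topping \cite{T97,Trep} and Waldron \cite{W1}. For general analytic
targets, Rupflin treated a single bubble on a constant map \cite{R1},
developing a method from \cite{MRS}, and several classes of trees with a
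nonconstant base and one bubble \cite{R2}. Weighted inequalities of this
type give continuity of the body map at finite-time singularities when
the target is the round two-sphere \cite{W2} or the bubbles are isolated
\cite{RWW}. To our knowledge it was not known whether \eqref{eq:LS} holds
near every bubble tree in an analytic target, or whether analyticity of
the target makes the bubbles unique. Jendrej, Lawrie and Schlag \cite{JLS}
pose the uniqueness question for flows from the plane to the round sphere.
It also arises for the Green--potential heat flow of Zhang \cite{Zhang},
whose bubble trees are obtained along subsequences. That flow exploits the
fact that a conformal factor changes the dynamics and leaves the energy
unchanged. We use the same fact, with a factor independent of time.

We answer both questions for general analytic targets in the negative.
Write $\log_k$ for the $k$-fold iterated logarithm.
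Theorem~\ref{thm:slow} gives, for every $k\ge1$, a closed analytic target
and a global solution on the round sphere with
\[
 \|f(t)-f_\infty\|_{L^2}\asymp\frac1{\log_kt}.
\]
Along this solution \eqref{eq:LS} fails for every $\gamma>1$. When $k=1$
the limit consists of an embedded base and one embedded bubble.
Theorem~\ref{thm:nonunique} gives a closed analytic target and a global
solution on a nearly round sphere which has a continuum of geometrically
distinct limiting bubble trees. The domain metric in this second theorem
is smooth but not analytic. We do not decide whether bubbles are unique
when both metrics are analytic, and both theorems concern infinite time.

The mechanism is the logarithm in the overlap of two spheres whose scales
are far apart. Using coordinates of the target as Lagrange multipliers, we
force the flow to respect transcendental relations such as
$y\log(1/x)=1$. On this curve an energy which is a power of $x$ is
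infinitely flat in $y$. A second use of the same relation magnifies the
effect of an infinitely flat change of the domain metric until it alters
the shape of a bubble. Warped targets were used to build smooth
counterexamples in \cite{T97,Twind}. Our analytic tools are standard:
modulation near a family of approximate equilibria, as in \cite{CP,JL},
and topological shooting, as in \cite{MZ}. The idea of realizing
prescribed finite-dimensional dynamics in a parabolic equation appears,
for example, in \cite{Polacik}.

Section~2 introduces the constraints and the target metrics. Section~3
constructs solutions which follow the constrained motion. Section~4 proves
the failure of \eqref{eq:LS}, and Section~5 proves nonuniqueness of
bubbles.

\section{Periods and the Target Metric}

On $S^2=\mathbb C\cup\{\infty\}$ write $z=e^{-s+i\theta}$. Fix a smooth
rotationally symmetric metric
\[
 h=\rho(s)(ds^2+d\theta^2),\qquad\int_\R\rho\,ds=2 .
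\]
Then $\rho\asymp\sech^2s$, and $\rho=\sech^2s$ gives the round metric
$h_0$. Put
\[
 Q(s)=2\arctan e^s,\qquad H(s)=\sin^2\frac{Q(s)}2=\frac1{1+e^{-2s}},
\]
so that $Q'=\sin Q=\sech s$ and $H'=\frac12\sech^2s$. Define
\begin{equation}\label{eq:AM}
 A(\ell)=\frac12\int_\R H(s-\ell)\rho\,ds,\qquad
 M(\ell)=\int_\R\sech^2(s-\ell)\rho\,ds=-4A'(\ell).
\end{equation}
The function $A$ decreases from $1$ to $0$, and
\begin{equation}\label{eq:mass}
 e^{-2|\ell|}\lesssim M(\ell)\lesssim(1+|\ell|)e^{-2|\ell|}.
\end{equation}
We write $A_0$ for the function $A$ of the round metric. It satisfies
$A_0(\ell)+A_0(-\ell)=1$. Substituting $e^{2s}$ as the variable of
integration and using partial fractions gives
\begin{equation}\label{eq:A0}
 A_0(\ell)=\int_\R H(s-\ell)H'(s)\,ds
 =\frac{\lambda\bigl(\log(1/\lambda)-1+\lambda\bigr)}{(1-\lambda)^2},
 \qquad\lambda=e^{-2\ell}.
\end{equation}

Our parameters are $q=(\ell,p)$, where $\ell=(\ell_0,\dots,\ell_m)$ and
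$p\in\R^d$. The first component of $p$ is denoted by $x$. Set
$H_i(s)=H(s-\ell_i)$. A \emph{period} is a function of the form
\begin{equation}\label{eq:period}
 C(q)=\sum_{i=0}^m\int_\R\psi_i(H_0,\dots,H_m,p)\,H_i'\,ds
\end{equation}
with real polynomials $\psi_i$. Periods are unchanged by a common
translation of the $\ell_i$, and each of their derivatives is bounded on
$\{|p|\le1\}$. They form a module over the polynomials in $p$, which
contains $1$ and the functions $A_0(\ell_j-\ell_i)$.

For polynomials $P,Y$ in $p$ and indices $i\ne j$, consider the periods
\begin{align*}
 R_{ij}[P]&=\int_\R\bigl(H_j(1-H_i)-P\,H_i(1-H_j)\bigr)H_i'\,ds,\\
 \Lambda_{ij}[P,Y]&=Y\bigl((1-P)^2A_0(\ell_j-\ell_i)+P(1-P)\bigr)-P .
\end{align*}

\begin{lemma}\label{lem:gate}
On the set $\{0<P<1/2\}$ the following hold.
\begin{enumerate}
\item $R_{ij}[P]=0$ if and only if $e^{-2(\ell_j-\ell_i)}=P$. At such
points $d(\ell_j-\ell_i)$ is a combination of $dR_{ij}$ and $dP$ with
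coefficients $O(1/P)$.
\item Where $R_{ij}[P]=0$, one has $\Lambda_{ij}[P,Y]=0$ if and only if
$Y\log(1/P)=1$. At common zeros $dY$ is a combination of $dR_{ij}$,
$d\Lambda_{ij}$ and $dP$ with coefficients $O(1/P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\lambda=e^{-2(\ell_j-\ell_i)}$. Since
$H_j(1-H_i)=\lambda H_i(1-H_j)$, we have
\[
 R_{ij}=(\lambda-P)J,\qquad J=\int_\R H_i(1-H_j)H_i'\,ds>0 .
\]
Moreover $J\ge1/6$ when $\ell_j\ge\ell_i$. This proves the first
assertion. By \eqref{eq:A0}, $\Lambda_{ij}=P(Y\log(1/P)-1)$ where
$\lambda=P$. The $\lambda$-derivative of \eqref{eq:A0} is
$O(\log(1/\lambda))$, so at a common zero
\[
 d\Lambda_{ij}=P\log(1/P)\,dY-Y\,dP+O(1)\,dR_{ij}.
\]
The second assertion follows.
\end{proof}

Equip the parameter space with the metric
\begin{equation}\label{eq:G}
 G=\sum_iM(\ell_i)\,d\ell_i^2+\sum_j\frac{dp_j^2}{1-p_j^2}.
\end{equation}
Let $C=(C_1,\dots,C_r)$ be periods. Let $I=(I_1,\dots,I_e)$ be smooth
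functions of $\ell$ whose derivatives of positive order are bounded, with
$r+e=m+d$. We call $(C,I)$ \emph{admissible} if there are $K,x_0>0$ and a
smooth map $\sigma$ from $\{(x,\iota):0<x<x_0,\ |\iota|<2x^2\}$ into
$\{|p|\le1/4\}$, with image $Z$, such that:
\begin{enumerate}
\item[(A1)] $(x,I,C)(\sigma(x,\iota))=(x,\iota,0)$.
\item[(A2)] On $Z$, the numbers $e^{|\ell_i|}$ and the norm of the inverse
of $D(x,I,C)$ are at most $x^{-K}$.
\item[(A3)] The $G$-gradient $X$ of $x|_Z$ satisfies $|XI|=o(x)\,Xx$,
uniformly as $x\to0$.
\end{enumerate}
Thus $C$ is a system of constraints, and the $I_\beta$ are approximate
first integrals of the constrained gradient flow of $x$.

We now define the target. Let
\[
 N=(S^2)^{m+1}\times(\R/2\pi\mathbb Z)^{d+r},\qquad
 g_0=\sum_{i=0}^mg_{S^2_i}+\tfrac12|dv|^2,
\]
where $v$ is the coordinate on the torus. Let $u_i$ be the polar angle on
the $i$-th sphere. The functions $\eta_i=\sin^2(u_i/2)$ and
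$(p,\mu)=\sin v\in\R^d\times\R^r$, with the sine taken componentwise, are
real-analytic on $N$. Let $\psi_{\alpha,i}$ be the polynomials defining
$C_\alpha$. For an integer $n\ge1$, set
\begin{equation}\label{eq:metric}
 g=g_0+\kappa x^{10n}\Bigl(
 \sum_{\alpha,i}\mu_\alpha\psi_{\alpha,i}(\eta,p)\,g_{S^2_i}
 +x^{2n}g_{S^2_0}\Bigr).
\end{equation}
For small $\kappa>0$ this is a real-analytic Riemannian metric. Norms of
differences of maps are taken in the standard product embedding of $N$
into Euclidean space.

We consider smooth \emph{corotational} maps
\[
 f(s,\theta)=\Bigl(
 \bigl(\sin u_i(s)\,e^{i\theta},\cos u_i(s)\bigr)_{i=0}^m,\ v(s)\Bigr),
 \qquad u_i(-\infty)=0,\quad u_i(\infty)=\pi,
\]
and identify $f$ with $U=(u_0,\dots,u_m,v)$. The diagonal action of $O(2)$
preserves $g$, so the flow preserves this class. For $\bq=(q,\mu)$ define
the model map $f_{\bq}$ by
\[
 U_{\bq}(s)=\bigl(Q(s-\ell_0),\dots,Q(s-\ell_m),\arcsin(p,\mu)\bigr).
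\]
Each spherical component is a conformal diffeomorphism. Hence $f_{\bq}$ is
harmonic for $g_0$. Its energy for $g$ is exactly
\begin{equation}\label{eq:F}
 E(f_{\bq})=4\pi(m+1)+2\pi F(\bq),\qquad
 F=2\kappa\bigl(x^{10n}\mu\cdot C(q)+x^{12n}\bigr).
\end{equation}
The metrics $g$ and $g_0$ agree to high order along $\{v=0\}$, so they
have the same harmonic maps with values in this set.

\section{Realization of Constrained Trajectories}

\begin{theorem}\label{thm:realization}
Let $(C,I)$ be admissible, and let $n$ be sufficiently large in terms of
$K$, $m$ and $d$. Then \eqref{eq:flow} has a smooth solution
$f:S^2\times[0,\infty)\to(N,g)$, with continuous parameters $\bq(t)$, such
that $|I|\le x^2$ and, as $t\to\infty$,
\begin{gather}
 x(t)\downarrow0,\qquad\log\frac1{x(t)}\asymp\log t,\label{eq:rate}\\
 |q-\sigma(x,I)|+|\mu|+\|f(t)-f_{\bq(t)}\|_{C^1(S^2)}=O(x^n),
 \label{eq:close}\\
 E(f(t))-4\pi(m+1)=(4\pi\kappa+o(1))\,x^{12n}.\label{eq:energy}
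\end{gather}
\end{theorem}

We write $O^*(x^a)$ for a quantity bounded by a constant times
$x^{a-K'}$, where $K'$ depends only on $K,m,d$. The constant may depend on
all the data, including $n$, but $K'$ may not. Only finitely many such
exponents occur. We choose $n$ much larger than all of them, and then work
in $\{x\le x_1\}$ with $x_1$ small.

By (A2) and the inverse function theorem, $\sigma$ extends to a smooth
right inverse of $(x,I,C)$ on a set $\{|C|<x^{K'}\}$. Its image $\Omega$
is open and has coordinates $(x,I,C)$. The first two derivatives of $q$ in
these coordinates are $O^*(1)$. On $\Omega$ define
\[
 S=DC\,G^{-1}DC^{T},\qquad
 X=G^{-1}\nabla x-G^{-1}DC^TS^{-1}DC\,G^{-1}\nabla x ,
\]
where $\nabla$ is the Euclidean gradient. The field $X$ is the
$G$-gradient of $x$ on the level sets of $C$, so it extends the field in
(A3). By \eqref{eq:mass} and (A2), the quantities $G^{\pm1}$, $S^{\pm1}$,
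$S^{\pm1/2}$, $X$ and their first derivatives are $O^*(1)$. If
$\partial_x$ denotes the coordinate field on $\Omega$, then
$G(X,\partial_x)=1$. Hence
\begin{equation}\label{eq:Xx}
 |\partial_x|_G^{-2}\le Xx=|X|_G^2\le1,
\end{equation}
and $(Xx)^{-1}=O^*(1)$.

The Lagrange multiplier of the constrained motion is
\[
 \mu_*(q)=-12n\,x^{2n-1}S^{-1}DC\,G^{-1}\nabla x .
\]
We measure the deviation from that motion by
\[
 \nu=\mu-\mu_*(q),\qquad\xi=C-S^{1/2}\nu,\qquad\zeta=C+S^{1/2}\nu .
\]

\subsection{Modulation}

For $w=(w_0,\dots,w_m,w_v)$ put
\[
 \langle w,\tilde w\rangle
 =\int_\R\Bigl(\sum_iw_i\tilde w_i+\tfrac12w_v\cdot\tilde w_v\Bigr)\rho\,ds,
 \qquad
 [w]=\sup_s\ \cosh s\,\Bigl(|w'|+\sum_i|w_i|\Bigr),
\]
and $\|w\|^2=\langle w,w\rangle$. The vectors $\partial_aU_{\bq}$, where
$a$ runs over the components of $\bq$, are mutually orthogonal. Their Gram
matrix is $G$ in the $q$-directions and $(1-\mu_\alpha^2)^{-1}$ in the
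$\mu_\alpha$-direction. We decompose a solution as
\begin{equation}\label{eq:orth}
 U(t)=U_{\bq(t)}+w(t),\qquad
 \langle w,\partial_aU_{\bq}\rangle=0\quad\text{for all }a,
\end{equation}
and study it while $q\in\Omega$, $x\le x_1$ and
\begin{gather}
 |I|\le x^2,\qquad|\xi|\le x^{3n},\label{eq:unstable}\\
 |\zeta|\le x^{3n},\qquad\|w\|\le x^{9n},\qquad[w]\le x^{8n}.
 \label{eq:stable}
\end{gather}
In this region the implicit function theorem continues \eqref{eq:orth}
smoothly in time and in the initial data. Also
\begin{equation}\label{eq:sizes}
 C,\nu=O^*(x^{3n}),\qquad\mu=O^*(x^{2n}),\qquad|df|=O^*(1).
\end{equation}
Since $w_v$ has mean zero, we have $|w_v|\lesssim[w]$.

\begin{lemma}\label{lem:modulation}
There is $c>0$ such that, in this region,
\begin{gather}
 G\dot q=-\nabla_qF+O^*(x^{16n}),\qquad
 \dot\mu=-\nabla_\mu F+O^*(x^{16n}),\label{eq:mod}\\
 \frac d{dt}\|w\|^2\le-c\|w\|^2+O^*(x^{20n}).\label{eq:w}
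\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal R(U)$ be the difference of the tension fields for $g$ and
$g_0$. The flow reads
\[
 \partial_tu_i=\rho^{-1}(u_i''-\sin u_i\cos u_i)+\mathcal R_i(U),\qquad
 \partial_tv=\rho^{-1}v''+\mathcal R_v(U).
\]
The term $\mathcal R$ is the contraction of $df\otimes df$ with the
difference of the two connections. Along $U$ the target coordinate $x$
differs from the parameter $x$ by $O(x^{8n})$. Thus \eqref{eq:metric}
gives
\begin{equation}\label{eq:R}
 \mathcal R(U)=O^*(x^{10n}),\qquad
 \mathcal R(U)-\mathcal R(U_{\bq})=O^*(x^{10n})[w]
\end{equation}
pointwise. The full tension of $f_{\bq}$ is $\mathcal R(U_{\bq})$, and
$g-g_0=O(x^{10n})$ along $f_{\bq}$. The first variation formula and
\eqref{eq:F} therefore yield
\begin{equation}\label{eq:RF}
 \langle\mathcal R(U_{\bq}),\partial_aU_{\bq}\rangle
 =-\partial_aF+O^*(x^{20n}).
\end{equation}

Substitution of \eqref{eq:orth} gives
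\begin{equation}\label{eq:weq}
 \partial_tw+\sum_a\dot\bq_a\partial_aU_{\bq}
 =-\mathcal Lw+\mathcal R(U)+\mathcal N,
\end{equation}
where
\[
 (\mathcal Lw)_i=\rho^{-1}\bigl(-w_i''+(1-2\sech^2(s-\ell_i))w_i\bigr),
 \qquad(\mathcal Lw)_v=-\rho^{-1}w_v'',
\]
and $|\mathcal N|\lesssim\rho^{-1}\sum_iw_i^2\lesssim[w]^2\le x^{16n}$.
The operator $\mathcal L$ is symmetric and annihilates every
$\partial_aU_{\bq}$. Pair \eqref{eq:weq} with $\partial_aU_{\bq}$ and use
\[
 \langle\partial_tw,\partial_aU_{\bq}\rangle
 =-\sum_b\dot\bq_b\langle w,\partial_a\partial_bU_{\bq}\rangle
 =O(\|w\|\,|\dot\bq|).
\]
The inverse of the Gram matrix is $O^*(1)$, so we first obtain
$\dot\bq=O^*(x^{10n})$. Then \eqref{eq:R} and \eqref{eq:RF} give
\eqref{eq:mod}. Here the factors $1-\mu_\alpha^2$ can be dropped because
$|\mu|^2\nabla_\mu F=O^*(x^{17n})$.

On $L^2(ds)$ the operator $-\partial_s^2+1-2\sech^2s$ has kernel spanned
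by $\sech s$, and the rest of its spectrum is $[1,\infty)$. By
\eqref{eq:orth} and the boundedness of $\rho$,
\begin{align*}
 \int w_i^2\rho\,ds
 &=\min_\beta\int\bigl(w_i-\beta\sech(s-\ell_i)\bigr)^2\rho\,ds\\
 &\lesssim\min_\beta\int\bigl(w_i-\beta\sech(s-\ell_i)\bigr)^2ds
 \le\int w_i(\mathcal Lw)_i\,\rho\,ds .
\end{align*}
The Poincar\'e inequality on $(S^2,h)$ gives the same bound for $w_v$.
Hence $\langle\mathcal Lw,w\rangle\ge c\|w\|^2$, with $c$ independent of
$\bq$. Pairing \eqref{eq:weq} with $w$ and applying Young's inequality
proves \eqref{eq:w}.
\end{proof}

From here to the end of the section, a prime denotes
$(2\kappa x^{10n})^{-1}d/dt$.

\begin{lemma}\label{lem:ode}
In the same region,
\begin{gather}
 x'=-12n\,x^{2n-1}(Xx)(1+o(1)),\qquad|I'|=o(x)|x'|,\label{eq:slow}\\
 \xi'=S^{1/2}\xi+O^*(x^{4n}),\qquad
 \zeta'=-S^{1/2}\zeta+O^*(x^{4n}).\label{eq:fast}
\end{gather}
\end{lemma}

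\begin{proof}
By \eqref{eq:F} and \eqref{eq:mod},
\[
 Gq'=-DC^T\mu-\bigl(12n\,x^{2n-1}+10n\,x^{-1}\mu\cdot C\bigr)\nabla x
 +O^*(x^{6n}),\qquad\mu'=-C+O^*(x^{6n}).
\]
Since $\mu\cdot C=O^*(x^{5n})$, the definitions of $X$ and $\mu_*$ give
\begin{equation}\label{eq:qprime}
 q'=-12n\,x^{2n-1}X-G^{-1}DC^T\nu+O^*(x^{5n}).
\end{equation}
The last two terms are $O^*(x^{3n})$. The estimate (A3) remains valid at
$q$, because $q$ lies within $O^*(x^{3n})$ of $\sigma(x,I)$ and
$(Xx)^{-1}=O^*(1)$. This proves \eqref{eq:slow}.

We have $DC\,X=0$, and both $q'$ and $D\mu_*$ are $O^*(x^{2n})$. Therefore
\[
 C'=-S\nu+O^*(x^{5n}),\qquad\nu'=-C+O^*(x^{4n}),\qquad
 (S^{1/2})'\nu=O^*(x^{5n}).
\]
These identities give \eqref{eq:fast}.
\end{proof}

\subsection{Selection of a global solution}

\begin{lemma}\label{lem:strict}
Suppose that $x=x_1$, $\zeta=0$ and $w=0$ initially. As long as
\eqref{eq:unstable} and \eqref{eq:stable} hold, $x$ decreases and the
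inequalities \eqref{eq:stable} are strict. If $|I|/x^2$ or $|\xi|/x^{3n}$
equals one, then its time derivative is positive.
\end{lemma}

\begin{proof}
By \eqref{eq:slow}, $x$ decreases, $x'=O^*(x^{2n})$, and $|I|/x^2$ has
positive derivative when it equals one. We have $(x^{3n})'=O^*(x^{5n})$,
while the least eigenvalue of $S^{1/2}$ is at least $x^{K'}$. By
\eqref{eq:fast}, the ratio $|\xi|/x^{3n}$ has positive derivative when it
equals one, and $|\zeta|/x^{3n}$ has negative derivative when it equals
one. Since $d(x^{18n})/dt=O^*(x^{30n})$, inequality \eqref{eq:w} shows
that $\|w\|/x^{9n}$ also has negative derivative when it equals one.

It remains to improve the bound on $[w]$. As $x$ decreases, we have
$|df|\le x(t)^{-K'}$ on $[0,t]$, and the $j$-th derivatives of the initial
map are $O(x(t)^{-K'j})$. Standard parabolic estimates at the scale
$x(t)^{K'}$ give $\|f(t)\|_{C^{19}}=O^*(1)$. The same bound holds for
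$f_{\bq}$. Interpolation on $S^2$ now yields
\[
 \|f-f_{\bq}\|_{C^1}
 \lesssim\|f-f_{\bq}\|_{L^2}^{9/10}\|f-f_{\bq}\|_{C^{19}}^{1/10}
 =O^*(x^{81n/10}).
\]
The spherical components of $f-f_{\bq}$ vanish at both poles, and
$|\partial_s|_h\asymp\sech s$. It follows that
$[w]=O^*(1)\|f-f_{\bq}\|_{C^1}<x^{8n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Let $\mathcal B$ be the product of the closed unit balls in $\R^e$ and
$\R^r$. The quantities $(x,I,\xi,\zeta)$ determine $\bq$. Hence each point
of $\mathcal B$ determines an initial map $f_{\bq}$ with $x=x_1$,
$\zeta=0$ and that value of $(I/x^2,\xi/x^{3n})$.

While \eqref{eq:unstable} holds, so does \eqref{eq:stable}, by
Lemma~\ref{lem:strict}. During this time \eqref{eq:Xx} and \eqref{eq:slow}
give
\begin{equation}\label{eq:xdot}
 x^{12n+K'}\lesssim-\dot x\lesssim x^{12n-1}.
\end{equation}
Thus $x$ stays away from zero on bounded time intervals. By
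\eqref{eq:sizes} the solution remains smooth there.

Suppose that each of these solutions eventually violates
\eqref{eq:unstable}. By Lemma~\ref{lem:strict}, it does so immediately
after it first reaches $\partial\mathcal B$. Continuous dependence on the
initial data shows that the exit time is continuous on $\mathcal B$. It
vanishes on $\partial\mathcal B$. The value of $(I/x^2,\xi/x^{3n})$ at the
exit time is therefore a retraction of $\mathcal B$ onto its boundary,
which is impossible.

Hence one solution is global and satisfies \eqref{eq:unstable} and
\eqref{eq:stable} for all time. Integration of \eqref{eq:xdot} gives
\eqref{eq:rate}. The estimate \eqref{eq:close} follows from
\eqref{eq:sizes} and the proof of Lemma~\ref{lem:strict}. Finally, Taylor
expansion of the energy and \eqref{eq:R} give
\[
 E(f)-E(f_{\bq})=O^*(x^{10n})\|w\|+O^*(1)[w]^2=O^*(x^{16n}).
\]
Together with \eqref{eq:F} and $\mu\cdot C=O^*(x^{5n})$, this proves
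\eqref{eq:energy}.
\end{proof}

\begin{remark}\label{rem:tree}
The model $f_{\bq}$ is an exact superposition of conformal
diffeomorphisms, at the scales $e^{-\ell_i}$, with values in different
factors. Suppose that $p\to0$. By \eqref{eq:close}, the bubble tree of
$f(t_j)$ is then read off from the numbers $\ell_i(t_j)$. The bounded ones
form the base. The others fall into groups with bounded differences, and
each group forms one bubble. The decomposition holds in $H^1\cap C^0$, so
there is no loss of energy and there are no necks.
\end{remark}

\section{Failure of the \L ojasiewicz--Simon Inequality}

For small $\varepsilon>0$ put
\[
 \Psi_k(\varepsilon)=\varepsilon\,\log_k\frac1\varepsilon\
 \prod_{j=1}^k\log_j\frac1\varepsilon .
\]
In particular $\Psi_1(\varepsilon)=\varepsilon\log^2(1/\varepsilon)$.

\begin{theorem}[Iterated logarithmic convergence]\label{thm:slow}
For every $k\ge1$ there are a closed real-analytic Riemannian manifold $N$
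of dimension $5k+3$ and a global smooth harmonic map heat flow $f$ from
the round sphere into $N$ with the following properties.
\begin{enumerate}
\item As $t\to\infty$, $f(t)$ converges to a bubble tree with base
$f_\infty$ and $k$ bubbles. Each component is a conformal harmonic
embedding of energy $4\pi$.
\item $\|f(t)-f_\infty\|_{L^2}\asymp1/\log_kt$.
\item The excess $\varepsilon(t)=E(f(t))-4\pi(k+1)$ is positive and tends
to zero. Along some sequence $t_j\to\infty$,
\[
 \|\tau(f(t_j))\|_{L^2}\lesssim\Psi_k(\varepsilon(t_j)).
\]
\end{enumerate}
Consequently, for every $\gamma>1$, the inequality \eqref{eq:LS} with
$E_*=4\pi(k+1)$ fails in every neighborhood of this tree.
\end{theorem}

\begin{proof}
\emph{Step 1: the constraints.}
Take $m=k$ and $p=(p_0,\dots,p_k)$, with $p_0=x$. Let $C$ consist of the
$2k$ periods
\[
 R_{0j}[p_{j-1}],\qquad\Lambda_{0j}[p_{j-1},p_j]\qquad(1\le j\le k),
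\]
and let $I=\sum_{i=0}^kA_0(\ell_i)-\frac12$. By Lemma~\ref{lem:gate}, the
constraints are solved by
\begin{equation}\label{eq:tower}
 p_j=\frac1{\log_j(1/x)},\qquad
 \ell_j=\ell_0+\frac12\log\frac1{p_{j-1}}\qquad(1\le j\le k).
\end{equation}
Since $A_0'<0$, the value of $I$ then determines $\ell_0$ smoothly. This
defines $\sigma$. From $A_0(0)=\frac12$ and \eqref{eq:A0} we obtain
$\ell_0=O(p_{k-1}/p_k)$.

All the $p_j$ are at least $x$. Lemma~\ref{lem:gate} expresses
$d(\ell_j-\ell_0)$ and $dp_j$ successively in terms of $dx$ and $dC$, with
coefficients bounded by powers of $1/x$. Then $dI$ determines $d\ell_0$.
This proves (A2). The field $V=\sum_i\partial_{\ell_i}$ is tangent to $Z$
and satisfies $Vx=0$. By \eqref{eq:AM} and \eqref{eq:G},
$0=G(X,V)=-4XI$. This proves (A3).

\medskip\noindent\emph{Step 2: the limit and the rate.}
Let $f$ be given by Theorem~\ref{thm:realization}. By \eqref{eq:tower} and
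\eqref{eq:close}, we have $\ell_0\to0$, and all the differences
$\ell_i-\ell_j$ with $i\ne j$ diverge. Remark~\ref{rem:tree} proves the
first assertion, with $f_\infty$ given by $U=(Q,0,\dots,0)$.

The torus component of $f_{\bq}-f_\infty$ has size comparable to $p_k$.
The zeroth spherical component is $O(p_{k-1}/p_k)$. For $j\ge1$, the
squared $L^2$ norm of the $j$-th component is a constant multiple of
$A_0(\ell_j)=O(p_{j-1}/p_j)$. Since $p_{j-1}=e^{-1/p_j}$, all the
spherical components are $o(p_k)$. By \eqref{eq:close} and
\eqref{eq:rate},
\[
 \|f(t)-f_\infty\|_{L^2}\asymp p_k\asymp\frac1{\log_kt}.
\]

\medskip\noindent\emph{Step 3: the tension.}
By \eqref{eq:energy} and \eqref{eq:rate}, for large $t$ we have
$\varepsilon>0$ and $\log(1/\varepsilon)\asymp\log t$. As $\varepsilon$ is
nonincreasing, it is positive at all times. Suppose that
$\|\tau(f(t))\|_{L^2}\ge a\Psi_k(\varepsilon(t))$ for all large $t$. The
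derivative of $1/\log_k(1/\varepsilon)$ is $1/\Psi_k(\varepsilon)$, and
$\dot\varepsilon=-\|\tau\|_{L^2}^2$. Therefore
\[
 \|f(t)-f_\infty\|_{L^2}
 \lesssim\int_t^\infty\frac{-\dot\varepsilon}{\|\tau\|_{L^2}}\,dt
 \le\frac1{a\log_k(1/\varepsilon(t))}.
\]
For large $a$ this contradicts Step~2, which proves the third assertion.
The last statement follows since
$\Psi_k(\varepsilon)^\gamma=o(\varepsilon)$ for $\gamma>1$.
\end{proof}

\begin{remark}
The inequality fails on every closed oriented surface $\Sigma$. Compose
the maps $f(t_j)$ with a fixed nonconstant holomorphic map
$\Sigma\to S^2$. The energy is multiplied by the degree, and the $L^2$
norm of the tension increases by at most a fixed factor.
\end{remark}

\section{Nonuniqueness of Bubbles}

We now send one bubble to each pole. For the round metric, a conservation
law keeps their scales symmetric. A perturbation which is flat at the
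poles breaks this symmetry by an oscillating amount, smaller than every
power of the scales. The constraints convert that amount into the shape of
a third bubble.

\begin{theorem}[Nonunique bubbles]\label{thm:nonunique}
There are a closed real-analytic Riemannian manifold $N$ of dimension
$16$, conformal harmonic embeddings $\omega_D:S^2\to N$ for $D>0$ with
pairwise nonisometric images, and a function $b\in C^\infty(S^2)$ with the
following property. For every small $\delta>0$ there are $D_0>0$ and a
global smooth harmonic map heat flow $f$ from $(S^2,(1+\delta b)h_0)$ into
$N$ such that:
\begin{enumerate}
\item As $t\to\infty$, $f(t)$ converges to a harmonic embedding, locally
in $C^1$ away from the two poles.
\item For every $D\ge D_0$ there is a sequence $t_j\to\infty$ along which
exactly three bubbles form. Two have energy $4\pi$ and are independent of
$D$. The third is $\omega_D$, of energy $8\pi$.
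\item Along another sequence $t_j\to\infty$ exactly four bubbles form,
each of energy $4\pi$.
\end{enumerate}
\end{theorem}

The conformal factor is a variant of Stieltjes' functions with vanishing
moments. Put
\[
 \Theta(\ell)=\sin^2\ell+\frac1{4+\ell^2},\qquad
 B(\ell)=e^{-2\cosh(\ell/2)}\,\Theta(\ell).
\]

\begin{lemma}\label{lem:factor}
There is a smooth rotationally symmetric function $b$ on $S^2$ such that,
for small $\delta$, the metric $h=(1+\delta b)h_0$ has area $4\pi$ and
satisfies $A=A_0+\delta B$.
\end{lemma}

\begin{proof}
The function $B$ is holomorphic for $|\operatorname{Im}\ell|<2$. On each
smaller strip it decays, with all derivatives, faster than every
exponential. Define
\[
 \beta(s)=\frac{2i}\pi\bigl(B(s+i\pi/2)-B(s-i\pi/2)\bigr),\qquad
 b=\beta\cosh^2s .
\]
Then $b$ is real. It extends smoothly to $S^2$ and vanishes to infinite
order at the poles. We have
$H(a\pm i\pi/2)=(1-e^{-2a})^{-1}$. In $|\operatorname{Im}a|\le\pi/2$ this
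function has a single pole, at zero, with residue $1/2$. Hence
\[
 \int_\R H(s-\ell)\beta(s)\,ds
 =\frac{2i}\pi\Bigl(\int_{\R+i\pi/2}-\int_{\R-i\pi/2}\Bigr)
 \frac{B(a)\,da}{1-e^{-2(a-\ell)}}=2B(\ell).
\]
This gives $A=A_0+\delta B$. Letting $\ell\to-\infty$ shows that
$\int\beta\,ds=0$.
\end{proof}

Fix this metric, with $0<\delta<1/10$ small. Take $m=4$ and $p=(x,y)$, and
set
\begin{gather*}
 C_1=R_{23}[x^{16}],\qquad C_2=\Lambda_{23}[x^{16},y/16],\qquad
 C_3=R_{12}[y^8],\\
 C_4=xA_0(\ell_4-\ell_3)+A_0(\ell_1-\ell_0)+A_0(\ell_2-\ell_0)-1,\\
 I_1=\ell_0,\qquad I_2=A(\ell_1)+A(\ell_2)-1 .
\end{gather*}
The periods do not depend on $\delta$. Write $D=\ell_4-\ell_3$.

\begin{lemma}\label{lem:admissible}
This system is admissible, with $K$ independent of $\delta$. With
$L=2\log\log(1/x)$, one has on $Z$
\begin{gather}
 \ell_0=o(1),\qquad\ell_1=-L+o(1),\qquad\ell_2=L+o(1),\qquad
 \ell_3=\ell_2+8\log\frac1x,\label{eq:scales}\\
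 A_0(D)=2\delta\,\Theta(L)(1+o(1)).\label{eq:D}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: solution of the constraints.}
Let $x$ be small and $|I|<2x^2$. By Lemma~\ref{lem:gate}, the first three
constraints say that
\[
 \ell_3-\ell_2=8\log\frac1x,\qquad y=\frac1{\log(1/x)}=e^{-L/2},\qquad
 \ell_2-\ell_1=2L .
\]
In particular $B(\pm L)=xe^{-y}\Theta(L)$. Put
$\bar\ell=(\ell_1+\ell_2)/2$. It is determined by
\[
 A(\bar\ell-L)+A(\bar\ell+L)=1+I_2 .
\]
At $\bar\ell=0$ the left side equals $1+2\delta B(L)=1+O(x)$. By
\eqref{eq:mass}, its derivative is at most $-cy^4$ for $|\bar\ell|\le1$.
Thus there is a unique solution, it is smooth in $(x,I)$, and
$\bar\ell=O(xy^{-4})$. This proves \eqref{eq:scales}.

Within distance $y$ of $\pm L$ we have $B'=O(x/y)$. Since
$\ell_0=O(x^2)$, the last constraint becomes
\[
 xA_0(D)=\delta B(\ell_1)+\delta B(\ell_2)+O(x^2)
 =2\delta xe^{-y}\Theta(L)+O(x^2y^{-5}).
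\]
The right side does not involve $D$, and
$(4+L^2)^{-1}\le\Theta(L)\le5/4$. Hence this equation determines $D$
smoothly and gives \eqref{eq:D}. It follows that $0<D=O(\log L)$. By
\eqref{eq:mass}, for small $x$,
\begin{equation}\label{eq:light}
 |A_0'(D)|\ge x,\qquad M(\ell_3)+M(\ell_4)\le x^{14}.
\end{equation}
We have constructed $\sigma$ and verified (A1).

\medskip\noindent\emph{Step 2: polynomial bounds.}
The bounds for $e^{|\ell_i|}$ follow from Step~1. Given $dx$, $dI$ and
$dC$, Lemma~\ref{lem:gate} determines $d(\ell_3-\ell_2)$, $dy$ and
$d(\ell_2-\ell_1)$. Next $dI_1$ and $dI_2$ determine $d\ell_0$ and
$d\bar\ell$. Finally $dC_4$ determines $dD$, by \eqref{eq:light}. Each
step costs at most a fixed power of $1/x$. This proves (A2), with $K$
independent of $\delta$, after decreasing $x_0$.

\medskip\noindent\emph{Step 3: the approximate first integrals.}
Differentiate $\sigma$ in $x$ with $I$ fixed. The derivatives of $y$ and
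$L$ are $O(1/x)$. Since $I_2$ is fixed, those of $\ell_1$ and $\ell_2$
have opposite signs. Hence the derivatives of $\ell_1,\ell_2,\ell_3$ are
$O(1/x)$. The equation $C_4=0$ and \eqref{eq:light} show that the
derivative of $\ell_4$ is $O(x^{-3})$. Using \eqref{eq:light} again, we
obtain $|\partial_x\sigma|_G\lesssim1/x$. By \eqref{eq:Xx},
\begin{equation}\label{eq:Xlower}
 |X|_G\gtrsim x .
\end{equation}

By \eqref{eq:light}, there are $\beta_1,\beta_2=O(x^{-2})$ such that
\[
 V_1=\partial_{\ell_0}+\beta_1\partial_{\ell_4},\qquad
 V_2=\partial_{\ell_1}+\partial_{\ell_2}+\partial_{\ell_3}
 +\beta_2\partial_{\ell_4}
\]
are tangent to $Z$. Both annihilate $x$, so both are $G$-orthogonal to
$X$. In view of \eqref{eq:AM}, this means that
\[
 M(\ell_0)XI_1=-\beta_1M(\ell_4)X\ell_4,\qquad
 4XI_2=M(\ell_3)X\ell_3+\beta_2M(\ell_4)X\ell_4 .
\]
We have $M(\ell_i)|X\ell_i|\le M(\ell_i)^{1/2}|X|_G$. Hence
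\eqref{eq:light} and \eqref{eq:Xlower} give
\[
 |XI|\lesssim x^5|X|_G\lesssim x^4|X|_G^2=x^4\,Xx .
\]
This is (A3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonunique}]
Apply Theorem~\ref{thm:realization}. The periods and $K$ do not depend on
$\delta$, so one metric on $N=(S^2)^5\times(\R/2\pi\mathbb Z)^6$ serves
for all small $\delta$. By \eqref{eq:close}, the relations
\eqref{eq:scales} and \eqref{eq:D} hold along the flow. Away from the
poles, $f(t)$ therefore converges to the harmonic embedding given by
\[
 (u_0,\dots,u_4)=(Q,\pi,0,0,0),\qquad v=0 .
\]

Let $\omega_D$ be the corotational map with
\[
 (u_0,\dots,u_4)=\bigl(\pi,\pi,\pi,Q(s),Q(s-D)\bigr),\qquad v=0 .
\]
It is a conformal harmonic embedding of energy $8\pi$, with induced metric
\[
 \bigl(\sech^2s+\sech^2(s-D)\bigr)(ds^2+d\theta^2).
\]
The length of the longest rotation orbit is an isometry invariant, because
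all circle subgroups of the isometry group of a Riemannian two-sphere are
conjugate. This length is strictly decreasing in $D>0$. Indeed, if $s$
maximizes the conformal factor for $D$ and $0<D'<D$, then the factor for
$D'$ is larger at $sD'/D$. Thus the images of the $\omega_D$ are pairwise
nonisometric.

The function $L(t)$ is continuous and tends to infinity. By \eqref{eq:D},
the limit points of $A_0(D(t))$ fill the interval $[0,2\delta]$. Define
$D_0>0$ by $A_0(D_0)=2\delta$. Then every $D\in[D_0,\infty]$ is the limit
of $D(t_j)$ along some sequence $t_j\to\infty$.

We now apply Remark~\ref{rem:tree}. Along every such sequence, the factors
with indices $1$ and $2$ each carry one bubble, at opposite poles. If $D$
is finite, the factors with indices $3$ and $4$ together carry the single
bubble $\omega_D$. If $D=\infty$, they carry two separate bubbles of
energy $4\pi$. This completes the proof.
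\end{proof}

\end{document}
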